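\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\nb}{\bar n}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\pf}{\noindent\textit{Proof}: }
\newcommand{\qed}{\hfill$\square$\medskip}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\begin{center}
{\Large\bf Bose-Einstein Condensation of Interacting Bosons\\[2mm]
down to the Percolation Threshold}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We study the Bose-Hubbard gas on the triangular lattice among independent hard impurities, with fixed repulsion and an arbitrary additional bounded potential. We prove that at any sufficiently high density the ground state is condensed \textit{if and only if} the impurity-free sites percolate. The required density does not depend on the impurity concentration. Up to the threshold itself, a single one-particle state contains almost all the particles of the infinite cluster. This locates a disorder-driven quantum phase transition exactly and determines its exponents: $5/36$ for the condensate density, $5/24$ for the critical one-body density matrix, $4/3$ for the crossover length and $91/48$ for the charge gap, as predicted by Vojta and Schmalian. The proof inserts one particle along a \textit{hierarchical random path} in the near-critical cluster.
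\end{abstract}

\noindent\textbf{Keywords:} Bose-Einstein condensation, random impurities, Bose glass, near-critical percolation\\
\textbf{AMS:} 82B10, 82B43, 82B44, 81V70

\section{Introduction}

\textbf{1.1} Kac and Luttinger \cite{KL} asked what becomes of \textit{Bose-Einstein condensation} (BEC) among randomly placed hard impurities. For the perfect gas the condensate collects in one exceptionally large hole. This was shown by Lenoble and Zagrebnov \cite{LZ} for the one-dimensional Luttinger-Sy model, and by Sznitman \cite{Sz}, using \cite{KPS}, for $d\ge2$. Condensation persists for repulsions that vanish fast enough as the volume grows \cite{BKP,BKPS}.

A \textit{fixed} repulsion changes the problem. No small hole can hold a macroscopic number of particles, so a condensate must extend through the pore space. As the impurities become denser, one expects a transition to an insulating \textit{Bose glass} \cite{FWGF}. One would like to know where this transition occurs and what its critical behaviour is.

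Percolation of the pore space is clearly necessary for BEC. Its sufficiency is delicate. Near the threshold the infinite cluster is a fractal, held together by single sites and by arbitrarily long one-dimensional tubes, and quantum fluctuations might destroy the condensate before the cluster falls apart. Simulations \cite{Sa} and spin-wave theory \cite{BMSV} indicate that they need not. Assuming that the critical cluster is ordered, Vojta and Schmalian \cite{VS} derived the exponents of the resulting transition for quantum rotors; see \cite{FS} for bosons without particle-hole symmetry. To our knowledge, this assumption has not been proved for any model with continuous symmetry.

\para{1.2} We prove it for the Bose-Hubbard model on the triangular lattice. Let $p$ be the fraction of free sites, $\theta(p)$ the density of the infinite cluster, and $\nb=\mu/U$ the nominal filling. Fix the hopping, the repulsion $U$, a bound on the external potential, and $\delta>0$. We show that, for all large $\mu$ and \textit{simultaneously for all} $p\ge p_c=1/2$,
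\begin{align*}
\text{condensate density}&=(1\pm\delta)\,\nb\,\theta(p),\\
\text{averaged one-body density matrix}&=(1\pm\delta)\,\nb\,\PP(x\lr y).
\end{align*}
For $p\le1/2$ there is no condensate. At $p=1/2$ a cluster of diameter $L$ has a charge gap of order $L^{-91/48}$. The precise statements are Theorems \ref{T1}--\ref{T3}.

\para{1.3} Our starting point is to average a change of measure over random paths and to estimate its second moment. This idea goes back to the unpredictable paths of Benjamini, Pemantle and Peres \cite{BPP}. It was used for synchronization in \cite{AMMSS}, for spin systems by Garban and Spencer \cite{GS}, and recently for BEC in the homogeneous hard-sphere gas by OpenAI \cite{OAI}. The closest rigorous result on diluted lattices is due to Dario and Garban \cite{DG}. They prove order for the classical $XY$ model on supercritical clusters, at a coupling that depends on $p$.

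The new difficulty is uniformity in $p$. For fixed $p>p_c$ one can walk around atypical regions. As $p\downarrow p_c$ this is impossible, since they occur on the bottlenecks of the cluster. We show that they can be \textit{crossed}. The cost of a thin region is paid off gradually, by randomizing the time of the crossing on successively larger scales.

\para{1.4} Section 2 defines the model. Section 3 reduces \textit{off-diagonal long-range order} (ODLRO) to an estimate on the overlap of two random paths. Section 4 studies the statistics of thin regions, and Section 5 constructs the paths. The main theorems are proved in Section 6, and their scope is discussed in Section 7.

\section{The Diluted Bose-Hubbard Model}

\textbf{2.1} We realize the triangular lattice as $\mathbb Z^2$ with edges in the directions $(1,0)$, $(0,1)$, $(1,-1)$. Distances are in the supremum norm, and $\Lambda_L=[-L,L]^2\cap\mathbb Z^2$. Independently, each site is \textit{open} with probability $p$. Otherwise it carries an impurity and is \textit{closed}. We write $x\lr y$ if an open path joins $x$ to $y$.

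For a finite set $G$ of open sites, the Hamiltonian on the boson Fock space over $\ell^2(G)$ is
\begin{equation}\label{H}
H_G=-t\sum_{x\sim y}a_x^*a_y+\sum_{x\in G}f_x(n_x),\qquad
f_x(n)=\frac U2\,n(n-1)+(V_x-\mu)\,n .
\end{equation}
The first sum is over ordered pairs of neighbours in $G$, and $n_x=a_x^*a_x$. The numbers $t,U>0$ and $V_0\ge0$ are fixed. The potential is arbitrary, subject to $|V_x|\le V_0$; it may be random and correlated with the impurities. We put $\nb=\mu/U$ and always take $\nb$ large. Constants $c,C>0$ depend at most on $t,U,V_0$, unless stated otherwise.

For a box $\Lambda$, let $\langle\cdot\rangle_\Lambda$ be the zero-temperature limit of the grand-canonical state on the open sites of $\Lambda$. The one-body reduced density matrix is
\[
\rho_\Lambda(x,y)=\langle a_x^*a_y\rangle_\Lambda ,
\]
extended by zero to closed sites. The state is a product over connected components. By the Perron-Frobenius theorem, on each component it is an average of non-negative ground states $\Psi$ with definite particle numbers. Hence $\rho_\Lambda(x,y)\ge0$, and it vanishes between different components.

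\para{2.2} Let $H=H_G-\inf\sigma(H_G)\ge0$, the infimum being over all particle numbers.

\begin{lemma}\label{Lnum}
For every $v\in G$,
\begin{equation}\label{num}
(n_v-\nb)^2\le C(H+\nb).
\end{equation}
In particular, in a ground state $\langle n_v\rangle=\nb+O(\nb^{1/2})$.
\end{lemma}
\pf A product trial state gives $\inf\sigma(H_G)\le\inf\sigma(H_{G\setminus v})+\min_nf_v(n)$. Since $a_u^*a_v+a_v^*a_u\le n_u+n_v$,
\[
H\ge\frac U4(n_v-\nb)^2-C-t\sum_{u\sim v}(n_u+n_v).
\]
For a given state choose $v$ to maximize $s=\langle(n_v-\nb)^2\rangle$. Then $\langle H\rangle\ge Us/4-C-12t(\nb+\sqrt s)$, which proves (\ref{num}). \qed

\para{2.3} We use the Harris, van den Berg-Kesten (BK) and Russo-Seymour-Welsh (RSW) inequalities, and the following results \cite{Ke,LSW,SW,No}.

\smallskip\noindent(a) One has $\theta(p)>0$ if and only if $p>1/2$.

\smallskip\noindent(b) Let $p=1/2$. The probability $\pi(r,R)$ of an open path from $\Lambda_r$ to $\partial\Lambda_R$ satisfies $\pi(r,R)\asymp\pi(r,s)\pi(s,R)$ for $r\le s\le R$, and $\pi(r,R)=(r/R)^{5/48+o(1)}$ as $R/r\to\infty$. The probability of both an open and a closed such path is $(r/R)^{1/4+o(1)}$. The cluster $\CC$ of the origin satisfies $\PP(|\CC|\ge n)=n^{-5/91+o(1)}$.

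\smallskip\noindent(c) For $p>1/2$ there is a length $\xi(p)=(p-1/2)^{-4/3+o(1)}$; we put $\xi(1/2)=\infty$. For $R\le\xi(p)$ the two arm probabilities in (b) are comparable to their critical values. A closed path from $\Lambda_{R/2}$ to $\partial\Lambda_R$ has probability at most $Ce^{-cR/\xi(p)}$. Moreover,
\begin{equation}\label{tau}
\theta(p)\asymp\pi(1,\xi(p)),\qquad \PP(0\lr x)\asymp\pi\big(1,\min\{|x|,\xi(p)\}\big)^2 .
\end{equation}

Splitting an annulus at the radius $\xi(p)$, we get from (b) and (c), uniformly in $p\ge1/2$,
\begin{equation}\label{two}
\PP(\text{an open and a closed path join }\Lambda_r\text{ to }\partial\Lambda_R)\le C(r/R)^{0.245}.
\end{equation}
Also $\PP(0\lr x)\ge c/(1+|x|)$ for all $p\ge1/2$.

\section{Insertion of a Particle}

Put $T_0=\nb^{-3/4}$. A \textit{schedule} from $x$ to $y$ of duration $T$ is a finite sequence of \textit{visits} $(v_i,J_i)$. The sites $v_i$ begin at $x$ and end at $y$, and consecutive ones are equal or adjacent. The $J_i$ are consecutive time intervals covering $[0,T]$, with lengths in $[T_0,2T_0]$.

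For two schedules, let $I(\Gamma,\Gamma')$ count the pairs of visits, one from each, that are at the same site and whose intervals are at distance at most $T_0$.

\begin{proposition}\label{Pins}
Let $G$ be connected and let $\Psi\ge0$ be a normalized ground state with definite particle number. Let $\Gamma,\Gamma'$ be independent copies of a random schedule in $G$ from $x$ to $y\ne x$, with non-random duration. Then
\begin{equation}\label{ins}
(\Psi,a_x^*a_y\Psi)\ge\nb\Big(\frac2M-1-C\nb^{-1/2}\Big),\qquad
M=\EE\exp\big(C\nb^{-1/4}I(\Gamma,\Gamma')\big).
\end{equation}
\end{proposition}
\pf \textit{Step 1. Change of measure.} Expand $e^{-TH}$ in the occupation basis. A history $\mathbf n$ is a piecewise constant function $[0,T]\to\mathbb N_0^G$, each of whose jumps moves one particle to a neighbouring site. A jump $u\to v$ has weight $t\sqrt{n_u^-n_v^+}$, where $\mp$ means just before and just after the jump. The diagonal part $F$ of $H$ contributes $\exp(-\int F(\mathbf n))$. We sum over histories and integrate over jump times.

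Let $W_0(\mathbf n)$ be the weight with boundary vectors $1_{\{n_x\ge\nb/2\}}\Psi$ at time $0$ and $1_{\{n_y\ge\nb/2\}}\Psi$ at time $T$. Let $W_1(\mathbf n)$ be the weight with boundary vectors $a_x^*\Psi$ and $a_y^*\Psi$. By Lemma \ref{Lnum} and Chebyshev's inequality,
\[
\int W_0\ge1-C/\nb,\qquad \int W_1=\mathcal G:=(a_y^*\Psi,e^{-TH}a_x^*\Psi).
\]

Turn $\Gamma$ into a trajectory $\gamma$ by delaying each change of site by an independent uniform time in $[0,T_0/4]$. Let $h_\Gamma(\gamma)$ be the density of its jump times. Adding one particle along $\gamma$ transforms $W_0$ into the density
\[
D_\Gamma(\mathbf n)=\sum_\gamma h_\Gamma(\gamma)\,W_0(\mathbf n-\gamma).
\]
The sum is over the trajectories compatible with $\Gamma$ whose jumps are jumps of $\mathbf n$, and for which $\mathbf n-\gamma\ge0$. This density has the same mass as $W_0$ and vanishes where $W_1$ does. The Cauchy-Schwarz inequality, applied to $\EE D_\Gamma$, gives
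\begin{equation}\label{CS}
(1-C/\nb)^2\le\mathcal G\;\EE\int\frac{D_\Gamma D_{\Gamma'}}{W_1}.
\end{equation}

\textit{Step 2. Cancellation.} Fix $\gamma,\gamma'$ and put $\mathbf m=\mathbf n-\gamma-\gamma'$. Then $m_v\ge0$, except that $m_v=-1$ is allowed while both trajectories are at $v$. The ratio
\[
W_0(\mathbf n-\gamma)\,W_0(\mathbf n-\gamma')/W_1(\mathbf n)
\]
consists of the following factors.

\smallskip\noindent(i) The diagonal energy is $F(\mathbf m)-U1_{\{\gamma=\gamma'\}}$, because $F$ is quadratic.

\smallskip\noindent(ii) A jump belonging to neither trajectory contributes $t$ times one factor for each of its endpoints $v$. If $k$ is the larger of the two values of $m_v$, this factor is $\sqrt k$, unless both trajectories are at $v$. In that case it is $(k+1)/\sqrt{k+2}$.

\smallskip\noindent(iii) A jump belonging to exactly one trajectory leaves $\mathbf m$ unchanged and contributes a factor at most $1$.

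\smallskip\noindent(iv) A jump $u\to v$ shared by both trajectories moves one unit of $\mathbf m$ from $v$ to $u$. It contributes $t^{-1}(m_u^-+2)^{-1/2}(m_v^++2)^{-1/2}$.

\smallskip\noindent(v) The boundary vector at time $0$ has squared norm
\[
\big(\Psi,1_{\{n_x\ge\nb/2\}}(n_x+1)^{-1}\Psi\big)\le(1+C\nb^{-1/2})/\nb ,
\]
and the same bound holds at time $T$.

\smallskip
We now sum over the jumps of type (ii). While $\gamma\ne\gamma'$, this gives exactly the contraction semigroup $e^{-sH}$. While $\gamma=\gamma'=v$, it gives $e^{-s(H^v-U)}$. Here $H^v$ acts on the space enlarged by the level $m_v=-1$ and has the modified hopping amplitudes of (ii).

\textit{Step 3. The operator $H^v$.} Let $\widetilde H$ be the direct sum of $H$ and of the block of $H^v$ at the level $m_v=-1$. That block is the compression of $H$ to $n_v=0$, plus the constant $f_v(-1)\ge0$. Hence $\widetilde H\ge0$, and (\ref{num}) holds for $\widetilde H$.

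Since $|(k+1)/\sqrt{k+2}-\sqrt k|\le1$, in any normalized state
\[
|\langle H^v-\widetilde H\rangle|\le2t\sum_{u\sim v}\langle m_u\rangle^{1/2}\le\tfrac12\langle\widetilde H\rangle+C\nb^{1/2}.
\]
Therefore $H^v\ge\widetilde H/2-C\nb^{1/2}$. Next,
\[
(m_v+2)^{-1}\le2/\nb+4(m_v-\nb)^2/\nb^2\le C/\nb+C\nb^{-2}(H^v+C\nb^{1/2}).
\]
By the spectral theorem and the choice of $T_0$,
\begin{equation}\label{Hv}
\|e^{-s(H^v-U)}\|\le e^{Cs\sqrt{\nb}},\qquad
\|(m_v+2)^{-1/2}e^{-T_0H^v/4}\|^2\le C/\nb .
\end{equation}

\textit{Step 4. Conclusion.} The jumps of one trajectory are at least $3T_0/4$ apart and equally far from $0$ and $T$. So the two trajectories stay together for that long before and after a shared jump. By (\ref{Hv}), a shared jump together with an interval $T_0/4$ on each side has norm at most $C/\nb$. Its time is integrated only once, which leaves an extra density factor $4/T_0$. Each shared jump thus costs at most $C\nb^{-1/4}$.

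There are at most $I$ pairs of jumps that can be shared, and the trajectories are together for a time at most $3T_0I$. Consequently
\[
\int\frac{D_\Gamma D_{\Gamma'}}{W_1}\le\frac{1+C\nb^{-1/2}}{\nb}\,e^{C\sqrt{\nb}\,T_0I}\,(1+C\nb^{-1/4})^I ,
\]
and (\ref{CS}) yields $\mathcal G\ge\nb(1-C\nb^{-1/2})/M$.

Finally, $0\le e^{-TH}\le1$ implies $4\mathcal G\le\|a_x^*\Psi+a_y^*\Psi\|^2$. Expanding the square and using Lemma \ref{Lnum}, we obtain (\ref{ins}). \qed

\section{Statistics of Thin Regions}

In Sections 4 and 5 we take $p\ge1/2$, and all estimates are uniform in $p$. We omit roundings to integers when they are immaterial.

\para{4.1} The geometric input is that a large cluster has much more volume than is needed to cross it. Let $Q$ be a square of side $b\ell$, and $Q^+$ the concentric square of side $3b\ell$. Tile $Q^+$ by \textit{cells} of side $\ell$.

\begin{lemma}\label{Lgeo}
For each small $\epsilon>0$ there is $c>0$ such that, for large $b$ and all $\ell\ge1$, the following hold with probability at least $1-\exp(-b^c)$.

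\noindent{\rm(i)} Any two sites connected in $Q^+$ are connected in $Q^+$ by an open path meeting at most $b^{1.83}$ cells.

\noindent{\rm(ii)} At most $b^\epsilon$ open clusters of $Q^+$ join $Q$ to $\partial Q^+$, and each of them meets at least $b^{91/48-\epsilon}$ cells.
\end{lemma}
\pf (i) Draw a grid of spacing $b^{0.9}\ell$ that includes $\partial Q^+$, and put $r=b^{0.72}\ell$. Call a cell \textit{special} if it is within $2r$ of the grid, or if an open and a closed path lead from its neighbourhood of radius $\ell$ to distance $r$.

There are at most $Cb^{1.82}$ cells of the first kind. By (\ref{two}), a cell is of the second kind with probability at most $b^{-0.175}$. Split the cells into $O(b^{1.44})$ classes, each of size of order $b^{0.56}$, within which these events are independent. By Chernoff's bound there are at most $Cb^{1.825}$ special cells, except with probability $\exp(-b^c)$.

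Consider an open path. Its parts before the first and after the last visit to the grid meet $O(b^{1.8})$ cells. Between successive visits it joins two boundary sites of a grid square. Replace this part by the open path in that square which is closest to one of the two boundary arcs. By duality, each site of the new path is on the arc or is adjacent to a closed path reaching the arc. So the new part meets only special cells. This proves (i).

(ii) Let $S$ be a square made of cells, of side $s=b^{1-\epsilon/4}\ell$. Write $jS$ for the concentric square of side $js$. We claim that, with probability at least $c$,
\begin{equation}\label{rich}
\begin{array}{l}
\text{an open circuit in }7S\text{ surrounds }3S\text{ and is joined}\\
\text{within }7S\text{ to at least }b^{91/48-\epsilon}\text{ cells of }S.
\end{array}
\end{equation}
The event is increasing, so we may take $p=1/2$. Let $X$ count the cells of $S$ joined to $\partial(7S)$. Then
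\[
\EE X\asymp(s/\ell)^2\pi(\ell,s)\gg b^{91/48-\epsilon}.
\]
Two cells at distance $r\ge\ell$ are both counted with probability at most
\[
C\pi(\ell,r)^2\pi(r,s)\le C\pi(\ell,s)^2(s/r)^{1/2}.
\]
Hence $\EE X^2\le C(\EE X)^2$. The claim follows from the Paley-Zygmund, RSW and Harris inequalities.

Every cluster in (ii) crosses, in the short direction, one of four rectangles of size $b\ell/2\times2b\ell$ surrounding $Q$. Consider one such rectangle $B$, crossed from left to right. Explore the lowest open crossing $\gamma_1$, then the lowest closed crossing above it, then the lowest open crossing $\gamma_2$ above that, and so on. By duality, every open crossing is connected in $B$ to some $\gamma_j$. By RSW and BK for the closed crossings, $\gamma_j$ exists with probability at most $Ce^{-cj}$. This bounds the number of clusters.

Condition on the exploration up to $\gamma_j$. It has revealed only sites in the part $B^-$ of $B$ that lies on or below $\gamma_j$. In the middle half of $B$ choose $cb^{\epsilon/4}$ columns of width $s$, at distance $10s$ from each other. In each column lower a square $S$ from above, cell by cell, until it is about to meet $\gamma_j$. Then $\gamma_j$ meets $3S$.

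Resample the sites of $B^-$ independently. Except with probability $\exp(-cb^{\epsilon/4})$, one of our squares satisfies (\ref{rich}). Follow the paths from its cells to the circuit, and then along the circuit, which meets $\gamma_j$. These paths stay between the vertical sides of $B$, so they avoid $B^-$ until they first touch $\gamma_j$. Thus the cells meet the cluster of $\gamma_j$ in the original configuration. Summing over $j$ proves (ii). \qed

\para{4.2} Choose a large integer $\ell_0$ and put
\begin{equation}\label{scales}
b_k=\lfloor\ell_{k-1}^{1/1000}\rfloor,\qquad \ell_k=b_k\ell_{k-1},\qquad \eps_k=\ell_k^{-1/100}.
\end{equation}
Thus $\eps_{k-1}\le b_k^{-10}$ and $\eps_k=b_k^{-0.01}\eps_{k-1}$. When $k$ is understood we write $b=b_k$. By enlarging $\ell_0$ we may absorb constants into small powers of $b$, at all levels at once.

Fix nested tilings by \textit{$k$-boxes} of side $\ell_k$. For $k\ge1$, a $k$-box $Q$ is \textit{bad} if (i) or (ii) of Lemma \ref{Lgeo} fails with $\ell=\ell_{k-1}$ and $\epsilon=0.005$. This event depends only on $Q^+$. Each level therefore splits into nine classes of independent boxes. H\"older's inequality across the levels, with exponents $2k^2$, shows that for any family containing $n_k$ boxes of level $k$,
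\begin{equation}\label{joint}
\PP(\text{all of them are bad})\le\prod_k\exp\Big(-\frac{n_kb_k^c}{18k^2}\Big)\le\prod_kb_k^{-10^5n_k}.
\end{equation}

We now define \textit{marked} boxes and \textit{defects} recursively. Two $k$-boxes are \textit{linked} if their indices are at distance at most $4$. A $k$-defect $Z$ is a linked component of the marked $k$-boxes, and $|Z|$ is the number of its boxes. It carries a weight $w(Z)$, and we put
\[
\zeta(Z)=\ln\Big(1+\frac{e^{12w(Z)}-1}{\eps_k}\Big).
\]
No $0$-box is marked. For $k\ge1$ the rules are as follows.

\smallskip\noindent(a) A $(k-1)$-defect $Z'$ is \textit{serious} if $|Z'|>b^{1/2}$ or $\zeta(Z')>1.8\ln b$. Otherwise $w(Z')\le b^{1.8}\eps_{k-1}$.

\smallskip\noindent(b) A $k$-box $Q$ is marked if it is bad, or if $Q^+$ meets two $(k-1)$-defects, or if $Q^+$ meets a serious one.

\smallskip\noindent(c) The \textit{children} of a $k$-defect $Z$ are the $(k-1)$-defects that meet $Q^+$ for some $Q\in Z$. With $q=b^{-1.85}$, we set
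\begin{equation}\label{w}
\widetilde w(Z)=b^2|Z|\eps_{k-1}+\sum_{Z'\text{ child}}w(Z'),\qquad
e^{12w(Z)}-1=q\,(e^{12\widetilde w(Z)}-1).
\end{equation}

A defect has at most one parent. Indeed, a non-serious defect has diameter less than $\ell_k$, and a serious one marks all the $k$-boxes around it. By induction, the marking of a $k$-box depends only on sites within distance $3\ell_k$ of it. Likewise, whether a finite set $Z$ is a defect, and its weight, depend only on sites within distance $10\ell_k$ of $Z$.

\begin{proposition}\label{Pdef}
A given $k$-box belongs to a defect with at least $n\ge1$ boxes with probability at most $\ell_k^{-20}e^{-n}$. In particular, all defects are almost surely finite.
\end{proposition}
\pf The event is local. We may therefore ignore bad boxes outside a large square and assume that all defects are finite. Put
\[
\mathcal M(Z)=\ln\ell_k+|Z|+2\zeta(Z),\qquad\beta=\ln b .
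\]
Let $Z$ contain $s$ bad boxes and have children $Z_1,\dots,Z_r$. We first show that
\begin{equation}\label{mass}
\mathcal M(Z)+|Z|+\frac12\sum_i(\beta+|Z_i|)\le\sum_i\mathcal M(Z_i)+5000\,\beta s .
\end{equation}

Let $S=\sum_i\zeta(Z_i)$. For $\eps\le1$ and $z_i\ge0$ one has $\prod(1+\eps z_i)\le1+\eps\prod(1+z_i)$. Since also $12b^2\eps_{k-1}\le1$, (\ref{w}) gives
\[
e^{\zeta(Z)}-1\le b^{-1.84}e^{|Z|}\,(e^S+12b^2|Z|).
\]
Hence $\zeta(Z)\le2|Z|+\max\{S-1.8\beta,\,0.2\beta\}$.

Every box of $Z$ is bad or is near a child, so $|Z|\le s+C\sum_i(1+|Z_i|/b)$. Thus $6|Z|\le6s+0.1\sum_i(\beta+|Z_i|)$, and (\ref{mass}) follows from
\begin{multline*}
\beta+6s+2\max\{-1.8\beta,\,0.2\beta-S\}+0.6\beta r\\
\le(r-1)\ln\ell_{k-1}+0.4\sum_i|Z_i|+5000\beta s .
\end{multline*}
As $1000\beta\le\ln\ell_{k-1}\le1001\beta$, this holds if $s\ge1$ or $r\ge2$. Otherwise $s=0$, $r=1$, and the child is serious. If $|Z_1|>b^{1/2}$, the left side is at most $2\beta\le0.4|Z_1|$. If $S>1.8\beta$, the left side is negative. This proves (\ref{mass}).

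Next we show, by induction on $k$, that
\begin{equation}\label{ind}
\EE\Big[1_{\{\text{all of }\mathcal B\text{ bad}\}}\prod_{Z\in\mathcal Z}1_{\{Z\text{ is a defect}\}}\,e^{20\mathcal M(Z)}\Big]
\le\prod_{Q\in\mathcal B}b_{\mathrm{level}(Q)}^{-10^5}.
\end{equation}
Here $\mathcal Z$ is any finite family of linked sets of $k$-boxes, and $\mathcal B$ is any finite family of boxes of levels above $k$.

For $k=0$ this is (\ref{joint}). For the induction step, sum over the possible children and the possible bad boxes of each $Z\in\mathcal Z$. Insert (\ref{mass}) and apply (\ref{ind}) at level $k-1$, with those bad boxes added to $\mathcal B$. This is allowed because distinct defects have no common children. There are at most $e^{6n}$ linked sets of $n$ boxes containing a given box. So the factor that remains for each $Z$ is at most
\[
e^{-20|Z|}\,2^{|Z|}\exp\Big(9b^2|Z|\sum_{n\ge1}e^{6n}\,b^{-10}e^{-10n}\Big)\le1 .
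\]
This proves (\ref{ind}). In particular, a given $Z$ is a defect with probability at most $\ell_k^{-20}e^{-20|Z|}$. It remains to sum over $Z$. \qed

\para{4.3} Call a site $x$ \textit{regular} if, for every $k\ge1$ and every translate of the tilings, no marked $k$-box lies within distance $\ell_k^2$ of $x$. The set $\mathcal R$ of regular sites is a translation-covariant function of the impurities. The next estimate is a relative one, so it remains useful when $\theta(p)$ is very small.

\begin{corollary}\label{Creg}
Given $\delta>0$, if $\ell_0$ is large then
\[
\PP(0\lr X,\ 0\notin\mathcal R)\le\delta\,\PP(0\lr X)
\]
for all $p\ge1/2$ and all sets of sites $X$, and also for $X=\infty$.
\end{corollary}
\pf Let $A_k$ be the event that regularity of $0$ fails at level $k$. Only $\ell_k^2$ translates matter, so $\PP(A_k)\le C\ell_k^{-16}$. The event is determined in $\Lambda_r$, where $r=2\ell_k^2$.

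If $X$ meets $\Lambda_{r+1}$, then $\PP(0\lr X)\ge c/r$. Otherwise $0\lr X$ implies that some $v\in\partial\Lambda_{r+1}$ is joined to $X$ outside $\Lambda_r$. This event is independent of $A_k$, and Harris' inequality gives $\PP(v\lr X)\le Cr\,\PP(0\lr X)$. In both cases
\[
\PP(A_k,\ 0\lr X)\le C\ell_k^{-12}\,\PP(0\lr X).
\]
Now sum over $k$. \qed

\section{Hierarchical Random Paths}

\textbf{5.1} We coarse-grain a cluster into connected \textit{pieces} of two kinds. Inside a \textit{free} piece the inserted particle can wait at many different places. A \textit{rigid} piece is only passed through. The weight of a piece will measure the cost incurred when two paths meet there.

Set $\kappa_0=\eps_0\ell_0^{-2}$ and, for $k\ge1$,
\begin{equation}\label{par}
\begin{gathered}
\kappa_k=b^{-0.018}\eps_{k-1},\qquad R_k=b^{1.835}\eps_{k-1},\qquad N_k=\lceil b^{1.88}\rceil,\\
m_k=b^{1.855}\eps_{k-1}/\kappa_{k-1},\qquad T_k=m_kT_{k-1}.
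\end{gathered}
\end{equation}
Note that $m_k\ge b^{1.855}$. The weight of a path of pieces is the sum of their weights.

\begin{lemma}\label{Lpieces}
Let $\CC$ be an open cluster of diameter at least $4\ell_K$. There are nested partitions of $\CC$ into connected $k$-pieces, $0\le k\le K$, of diameter at most $300\ell_k$. Each $k$-piece $P$ has a weight $\kappa_k(P)$ and a duration $T(P)\le T_k$, and the following hold.

\noindent{\rm(a)} A free $k$-piece has weight $\kappa_k$ and duration $T_k$. The free pieces meeting a given $k$-box have total weight at most $\eps_k$.

\noindent{\rm(b)} Each rigid $k$-piece lies in a $k$-defect $Z$. It is a single $(k-1)$-piece with unchanged duration, and
\[
\kappa_k(P)=\kappa_{k-1}(P)\,w(Z)/\widetilde w(Z).
\]
The rigid pieces in $Z$ have total $\kappa_{k-1}$-weight at most $\widetilde w(Z)$.

\noindent{\rm(c)} For $k\ge1$, a free $k$-piece contains $N_k$ free $(k-1)$-pieces, called its hubs. Any two of its $(k-1)$-pieces are joined inside it by a simple path of weight at most $R_k$.

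\noindent{\rm(d)} For every $k$-piece, $T(P)/\kappa_k(P)\le T_k/\kappa_k$.
\end{lemma}
\pf The $0$-pieces are the single sites, and all of them are free. Suppose that level $k-1$ has been constructed.

Let $Q$ be an unmarked $k$-box and $\mathcal D$ a cluster of $Q^+$ that meets $Q\cap\CC$. Then $\mathcal D$ reaches $\partial Q^+$. Call the collection of $(k-1)$-pieces meeting $\mathcal D$ a \textit{seed} of $Q$. There are at most $b^{0.005}$ seeds of $Q$, and their union has diameter at most $4\ell_k$.

The square $Q^+$ meets at most one $(k-1)$-defect, and this defect is not serious. By Lemma \ref{Lgeo}(ii), $\mathcal D$ therefore meets at least $b^{1.89}-b^{1/2}$ unmarked $(k-1)$-boxes. A piece meeting such a box is free, and a piece meets boundedly many boxes. So each seed contains $N_k$ free pieces. By Lemma \ref{Lgeo}(i), any two pieces of a seed are joined within it by a path of weight at most
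\[
b^{1.83}\eps_{k-1}+b^{1.8}\eps_{k-1}\le2b^{1.83}\eps_{k-1}.
\]

Choose a maximal family of disjoint seeds. Every other seed intersects a chosen one. We enlarge the chosen seeds in $25$ rounds, one for each class of box indices modulo $5$. In a round, for each unmarked $Q$ of that class, we attach all still unassigned pieces of the seeds of $Q$ to pieces already assigned. We do this by a forest of paths of least weight within the union of the seeds of $Q$. Different boxes of one class do not interfere. Each round adds at most $4\ell_k$ to the radius and at most $2b^{1.83}\eps_{k-1}$ to the weighted radius.

The enlarged seeds are the free $k$-pieces. They satisfy (c) and the diameter bound. At most $Cb^{0.005}\le\eps_k/\kappa_k$ of them meet a given $k$-box, which gives (a).

The unassigned $(k-1)$-pieces are declared to be rigid $k$-pieces. They meet only marked $k$-boxes. Among those in a defect $Z$, the formerly free ones weigh at most $b^2|Z|\eps_{k-1}$, and the others lie in children of $Z$. This gives (b).

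Finally, $w(Z)\ge q\,\widetilde w(Z)$ by (\ref{w}) and convexity. Hence for a rigid piece
\[
T(P)/\kappa_k(P)\le b^{1.85}\,T_{k-1}/\kappa_{k-1}\le T_k/\kappa_k ,
\]
which is (d). \qed

\para{5.2} A \textit{$k$-schedule} is a sequence of visits $(P_i,J_i)$ to $k$-pieces. The intervals $J_i$ are consecutive, cover $[0,T]$, and satisfy $T(P_i)\le|J_i|\le2T(P_i)$. The first and last pieces are free and contain $x$ and $y$ respectively.

The part of a schedule from one free visit to the next is a \textit{link}. We require that each link either repeats the same free piece or is a simple path of adjacent pieces. A $0$-schedule is then a schedule in the sense of Section 3.

A visit of $\Gamma$ and a visit of $\Gamma'$ form a \textit{close pair} if they are at the same piece and their intervals are at distance at most $T_k$. Each visit belongs to at most six close pairs. Indeed, free visits last at least $T_k$, and two visits to the same rigid piece are separated by a free visit. Put
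\[
\Phi_k(\Gamma,\Gamma')=\sum_{\text{close pairs}}\kappa_k(P),\qquad\text{so that}\quad\Phi_0=\kappa_0I .
\]

Suppose that $x$ and $y$ are regular. We refine a $k$-schedule into a random $(k-1)$-schedule as follows.

\smallskip\noindent(1) For each link, delay all its transition times by one common amount, uniform in $[0,T_k/4]$. For each free visit, choose one of its hubs uniformly. All these choices are independent.

\smallskip\noindent(2) Keep the rigid visits, with their delayed intervals.

\smallskip\noindent(3) For each transition between two distinct $k$-pieces, fix adjacent $(k-1)$-pieces as exit and entrance. For a repetition, use one fixed hub as both. At the two ends of the schedule use the $(k-1)$-pieces of $x$ and $y$, which are free.

\smallskip\noindent(4) Replace a free visit by a \textit{leg} from its entrance to the chosen hub, a \textit{wait} at that hub, and a leg to its exit. The legs follow fixed paths from Lemma \ref{Lpieces}(c) and spend exactly $T(P)$ at each piece $P$. The wait fills the remaining time and is cut into visits with lengths in $[T_{k-1},2T_{k-1}]$.

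\smallskip
By Lemma \ref{Lpieces}(d), a leg lasts at most $R_kT_{k-1}/\kappa_{k-1}=b^{-0.02}T_k$. The delayed free interval has length at least $3T_k/4$, so step (4) is possible. A simple link is refined into a simple path from hub to hub, and a repetition passes through a free piece. Hence the result is a $(k-1)$-schedule, with the same total duration.

\begin{lemma}\label{Lref}
For independent refinements of two given $k$-schedules,
\[
\EE\,e^{\Phi_{k-1}}\le\exp(\Phi_k+b_k^{-8}).
\]
\end{lemma}
\pf Write $m,R,N$ for $m_k,R_k,N_k$. Since $T_{k-1}+T_k/4\le T_k$, every close pair of the refinements comes from a close pair at level $k$. Accordingly,
\[
\Phi_{k-1}=X_{\rm rig}+\sum_\alpha X_\alpha ,
\]
where $\alpha$ runs over the close pairs of free visits.

\textit{Rigid pairs.} Condition on the second refinement. The contributions $Y_a$ of the links $a$ of the first schedule are then independent. The rigid part of a link is a simple path in one defect $Z$. Let $c_a$ be the total $\kappa_{k-1}$-weight of its close pairs at level $k$. Then
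\[
0\le Y_a\le c_a\le6\widetilde w(Z).
\]
A pair remains close only if the delay falls in a given interval of length $6T_{k-1}$. Hence $\EE Y_a\le24c_a/m\le qc_a$. By convexity, used twice, and by (\ref{w}),
\[
\tfrac12\ln\EE e^{2Y_a}\le\tfrac12\ln\big(1+q(e^{2c_a}-1)\big)\le c_a\,\frac{w(Z)}{\widetilde w(Z)} .
\]
Thus $\frac12\ln\EE e^{2X_{\rm rig}}$ is at most the rigid part of $\Phi_k$.

\textit{Free pairs.} We always have
\[
X_\alpha\le C(R+m\kappa_{k-1})\le Cb^{1.855}\eps_{k-1}\le Cb^{-8.1}.
\]
At most $24$ pairs involve a first or last visit, and together they contribute at most $b^{-8}$.

Consider any other pair. Given the hubs, two legs reach a common piece at close times with probability at most $C/m$. A given piece on a leg is the other schedule's hub with probability at most $1/N$. The two hubs agree with probability $1/N$. Therefore
\[
\EE X_\alpha\le C\Big(\frac Rm+\frac RN+\frac{m\kappa_{k-1}}N\Big)\le Cb^{-0.02}\eps_{k-1}\le\frac{\kappa_k}2 .
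\]

Each $X_\alpha$ depends on two hubs and four delays, and each of these variables enters at most twelve of the $X_\alpha$. So the $X_\alpha$ split into $100$ classes of independent variables. Since $200X_\alpha\le1$, H\"older's inequality and $e^s\le1+2s$ on $[0,1]$ give, for the sum over these pairs,
\[
\tfrac12\ln\EE\exp\Big(2\sum X_\alpha\Big)\le2\sum\EE X_\alpha .
\]
This is at most the free part of $\Phi_k$. The Cauchy-Schwarz inequality combines the two estimates. \qed

\begin{proposition}\label{Ppath}
Given $\delta>0$, take $\ell_0$ large. Almost surely the following holds. If two regular sites $x,y$ are joined by an open path of diameter $D$, there is a random schedule from $x$ to $y$, of non-random duration, such that
\[
\EE\,e^{\kappa_0I(\Gamma,\Gamma')}\le1+\delta .
\]
It uses only open sites within distance $D^{0.9995}$ of that path.
\end{proposition}
\pf Let $K\ge0$ be the largest integer with $\ell_{K+1}\le D$, and let $K=0$ if there is none. Then $D<\ell_{K+2}<\ell_K^2$. Since $x$ is regular, all $K$-pieces meeting the path are free.

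Among these pieces choose a simple path from $x$ to $y$, and spend time $T_K$ at each piece. For two copies of this $K$-schedule, Lemma \ref{Lpieces}(a) gives
\[
\Phi_K\le C(\ell_{K+2}/\ell_K)^2\eps_K\le b_{K+1}^{-5}.
\]
Refine the two copies independently down to level $0$. By Lemma \ref{Lref},
\[
\EE e^{\Phi_0}\le\exp\sum_kb_k^{-5}\le1+\delta .
\]
The refinements stay inside the chosen $K$-pieces, and $300\ell_K\le D^{0.9995}$ when $K\ge1$. \qed

\section{Off-Diagonal Long-Range Order and Condensation}

\textbf{6.1} In the three theorems below, $0<\delta<1$ is arbitrary and $\mu_0=\mu_0(t,U,V_0,\delta)$ is finite and \textit{independent of $p$}. The scale $\ell_0$, which defines $\mathcal R$, depends only on $\delta$. We prove each statement with $C\delta$ in place of $\delta$, which suffices.

\begin{theorem}\label{T1}
Let $\mu\ge\mu_0$ and $p\ge1/2$. Almost surely,
\begin{equation}\label{quench}
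\rho_\Lambda(x,y)\ge(1-\delta)\,\nb
\end{equation}
whenever $x,y\in\mathcal R$ are joined by an open path of diameter $D$ whose $D^{0.9995}$-neighbourhood lies in $\Lambda$. For all sites $x,y$,
\begin{equation}\label{ann}
\begin{split}
(1-\delta)\,\nb\,\PP(x\lr y)&\le\liminf_{L\to\infty}\EE\rho_{\Lambda_L}(x,y)\\
&\le\limsup_{L\to\infty}\EE\rho_{\Lambda_L}(x,y)\le(1+\delta)\,\nb\,\PP(x\lr y).
\end{split}
\end{equation}
\end{theorem}
\pf Fix $\ell_0$ as in Corollary \ref{Creg} and Proposition \ref{Ppath}. The number $\kappa_0$ does not depend on $\mu$, since $T_0$ only sets the unit of time. Choose $\mu_0$ so large that $C\nb^{-1/4}\le\kappa_0$ in (\ref{ins}) and $\nb^{-1/2}\le\delta$.

Propositions \ref{Pins} and \ref{Ppath} now give (\ref{quench}), for each ground state $\Psi$ on the component of $x$. The case $x=y$ is Lemma \ref{Lnum}.

By Corollary \ref{Creg}, $\PP(x\lr y;\ x,y\in\mathcal R)\ge(1-2\delta)\PP(x\lr y)$. Fatou's lemma gives the lower bound in (\ref{ann}). The upper bound follows from the Cauchy-Schwarz inequality and Lemma \ref{Lnum}, since $\rho_\Lambda(x,y)=0$ unless $x\lr y$. \qed

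By (\ref{tau}), the averaged density matrix at $p=1/2$ decays as $|x-y|^{-5/24+o(1)}$. For $p>1/2$ it follows this law up to the length $(p-1/2)^{-4/3+o(1)}$. Beyond that length it stays of order $\nb\,\theta(p)^2$, so there is ODLRO.

\para{6.2} Let $\lambda_1(L)\ge\lambda_2(L)\ge\dots$ be the eigenvalues of $\rho_{\Lambda_L}$. For $p>1/2$, let $\varphi_L$ be the normalized indicator function of the intersection of $\Lambda_L$ with the infinite cluster.

\begin{theorem}\label{T2}
Let $\mu\ge\mu_0$. If $p\le1/2$, then $\lambda_1(L)/|\Lambda_L|\to0$ almost surely. If $p>1/2$, then almost surely
\begin{equation}\label{BEC}
(1-\delta)\,\nb\,\theta(p)\le\liminf_{L\to\infty}\frac{(\varphi_L,\rho_{\Lambda_L}\varphi_L)}{|\Lambda_L|}
\le\limsup_{L\to\infty}\frac{\lambda_1(L)}{|\Lambda_L|}\le(1+\delta)\,\nb\,\theta(p),
\end{equation}
and $\limsup_L\lambda_2(L)/|\Lambda_L|\le\delta\,\nb\,\theta(p)$.

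Thus there is BEC if and only if $p>1/2$, and the condensate density vanishes as $(p-1/2)^{5/36+o(1)}$ when $p\downarrow1/2$.
\end{theorem}
\pf The matrix $\rho_{\Lambda_L}$ is block diagonal, and its diagonal entries are at most $(1+\delta)\nb$. By the ergodic theorem, the largest intersection of a finite cluster with $\Lambda_L$ has $o(|\Lambda_L|)$ sites. The infinite cluster contributes $(\theta(p)+o(1))|\Lambda_L|$ sites. This proves the first statement and the upper bound in (\ref{BEC}).

Let $p>1/2$ and put $L'=L-(2L)^{0.9995}$. Closed clusters have exponential tails. By the Borel-Cantelli lemma, for all large $L$ an open circuit in $\Lambda_{L'}$ surrounds $\Lambda_{L'-\sqrt L}$. Let $S_L$ be the set of regular sites of the infinite cluster in the smaller box. Any two of them are joined within $\Lambda_{L'}$ through this circuit, so (\ref{quench}) applies to them.

By the ergodic theorem and Corollary \ref{Creg}, $\lim|S_L|/|\Lambda_L|\ge(1-\delta)\theta(p)$. All entries of $\rho_{\Lambda_L}$ are non-negative, and the lower bound in (\ref{BEC}) follows. Subtracting it from the trace over the infinite cluster bounds $\lambda_2$. The exponent follows from (\ref{tau}). \qed

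\para{6.3} Let $p=1/2$ and let $\CC$ be the cluster of the origin. Write $E_N$ for the lowest energy of $H_{\CC}$ with $N$ particles, and let $N(\mu)$ be the smallest minimizer of $E_N$. The \textit{charge gap} is
\[
\Delta(\CC)=E_{N+1}+E_{N-1}-2E_N,\qquad N=N(\mu).
\]

\begin{theorem}\label{T3}
Put $z=91/48$. For Lebesgue-almost every $\mu\ge\mu_0$ and every $\epsilon>0$,
\[
\liminf_{L=2^j\to\infty}\PP\big(L^{-z-\epsilon}\le\Delta(\CC)\le L^{-z+\epsilon}\ \big|\ \diam\CC\ge L\big)\ge1-\delta .
\]
\end{theorem}
\pf The conditioning event has probability $L^{-5/48+o(1)}$. Lemma \ref{Lgeo}(ii) with $\ell=1$, and the tail of $|\CC|$ in \textbf{2.3}(b), show that
\begin{equation}\label{size}
L^{z-\epsilon/2}\le|\CC|\le L^{z+\epsilon/2}
\end{equation}
with conditional probability tending to $1$.

\textit{Upper bound.} Let $S=\CC\cap\mathcal R$. By translation invariance, Corollary \ref{Creg} and \textbf{2.3}(b),
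\[
\EE\Big[\frac{|\CC\setminus S|}{|\CC|};\ \diam\CC\ge L\Big]=\PP(0\notin\mathcal R,\ \diam\CC\ge L)\le C\delta\,\PP(\diam\CC\ge L).
\]
Hence $|S|\ge|\CC|/2$ with conditional probability at least $1-C\delta$.

Put $A=\sum_{x\in S}a_x$ and take the ground state with $N(\mu)$ particles. We may assume that $\delta$ is small, so that (\ref{quench}) gives $\langle AA^*\rangle\ge\langle A^*A\rangle\ge\nb|S|^2/2$. Therefore
\begin{align*}
\tfrac12\nb|S|^2\Delta(\CC)&\le\langle AHA^*\rangle+\langle A^*HA\rangle=\langle[A,[H,A^*]]\rangle\\
&\le\sum_{x\in S}\big(V_x-\mu+2U\langle n_x\rangle\big)\le C\nb|S| .
\end{align*}
Thus $\Delta(\CC)\le C/|S|$, and (\ref{size}) gives the upper bound.

\textit{Lower bound.} The function $N(\mu)$ is non-decreasing. On each interval where it is constant, $\Delta(\CC)$ is at least the length of that interval. By Lemma \ref{Lnum}, a bounded interval $J\subset[\mu_0,\infty)$ meets at most $C_J|\CC|$ such intervals. So the set of $\mu\in J$ with $\Delta(\CC)<s$ has measure at most $C_J|\CC|s$. Consequently
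\[
\int_J\PP\big(\Delta(\CC)<L^{-z-\epsilon},\ |\CC|\le L^{z+\epsilon/2}\ \big|\ \diam\CC\ge L\big)\,d\mu\le C_JL^{-\epsilon/2}.
\]
This is summable over $L=2^j$, so the integrand tends to $0$ for almost every $\mu$. Taking rational $\epsilon$ completes the proof. \qed

\section{Comments and discussion}

\textbf{7.1 The nature of the condensate}

\smallskip\noindent
In the perfect gas the condensate lives in the largest hole, whose volume is logarithmic. With fixed repulsion and at high density it lives on the whole infinite cluster, and the constant function on that cluster captures all but a small fraction of the particles there. We have bounded the second eigenvalue by a small multiple of the first. We have not shown that it is $o(|\Lambda_L|)$.

\para{7.2 The Bose glass and the dynamical exponent}

\smallskip\noindent
Suppose that the $V_x$ are i.i.d., independent of the impurities, and have a density. For $p\le1/2$ the particle density is $\EE[N(\mu)/|\CC|;\ 0\text{ open}]$. A common shift of the $V_x$ on $\CC$ is equivalent to a shift of $\mu$. Hence the jumps of $N(\mu)$ have absolutely continuous laws, and the particle density is absolutely continuous in $\mu$. By Lemma \ref{Lnum} it is unbounded.

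So at $p=1/2$ the compressibility is finite and positive on a set of $\mu\ge\mu_0$ of positive measure. At almost all these compressible critical points, Theorem \ref{T3} gives the gap exponent $z=91/48$, rather than the value $z=d=2$ proposed for compressible bosons in \cite{FWGF}. The reason is that the gap is set by the volume of the coherent cluster, while all clusters contribute to the compressibility. This says nothing about the generic transition, which is driven by quantum fluctuations at fixed $p>p_c$.

\para{7.3 The hypotheses}

\smallskip\noindent
Some condition such as $\mu\ge\mu_0$ is necessary: for small $t/U$ and low integer filling, even the clean lattice is a Mott insulator. Our value of $\mu_0$ is very large, and we have not tried to optimize it.

Proposition \ref{Pins} holds on any graph of bounded degree. The triangular lattice enters through the estimates of \textbf{2.3} and Lemma \ref{Lgeo}. We do not know a substitute for that lemma near the threshold in three dimensions, where the corresponding question remains open.

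\end{document}
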